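# Nonlinear Landau damping for arbitrarily large perturbations of the quantum electron gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hartree equation for infinitely many electrons in $\mathbb R^3$, with unscreened Coulomb interaction and a neutralizing background. We prove global existence and uniqueness for all states of finite free energy relative to a Fermi–Dirac equilibrium. For any given density and charge, and all sufficiently high temperatures, every such solution returns to equilibrium, however large the perturbation. At every positive temperature, the same holds for perturbations of small free energy. The only a priori bound used is the free energy built from the monotone relative entropy of Lewin and Sabin.

## 1. Introduction

Let $p=-i\nabla$ on $L^2(\mathbb R^3)$. Fix $T>0$, $\mu\in\mathbb R$ and $\kappa>0$, and put
$$f(E)=\big(1+e^{(E-\mu)/T}\big)^{-1},\qquad \gamma_f=f(p^2).$$
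The state $\gamma_f$ has a constant density $\rho_f$. The Hartree equation of the electron gas is
$$i\partial_t\gamma=[p^2+V,\gamma],\qquad -\Delta V=\kappa(\rho-\rho_f),\tag{1}$$
where $0\le\gamma\le1$ and $\rho(x)=\gamma(x,x)$. The *plasma frequency* is $\omega=\sqrt{2\kappa\rho_f}$.

Let $\mathcal H(A,B)$ be the relative entropy of [1] for the function $x\log x+(1-x)\log(1-x)$. The relative free energy is
$$\mathcal F(\gamma)=T\,\mathcal H(\gamma,\gamma_f)+\frac1{2\kappa}\|\nabla V\|_2^2 .$$
Here $V$ is the solution of the Poisson equation in $\dot H^1\subset L^6$, and $\mathcal F=\infty$ if there is none.

A *solution* of (1) is a family $\gamma(t)$, $t\in\mathbb R$, such that $\mathcal F(\gamma(t))$ is locally bounded, $V(t,x)$ is continuous, and $\gamma(t)=U(t,0)\gamma(0)U(t,0)^*$. Here $U$ is the propagator of $p^2+V(t)$. It is well defined because $\mathcal F$ controls $\|V\|_\infty$ (Lemma 4).

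We say that a solution *returns to equilibrium* if, as $t\to\pm\infty$,
$$\|V(t)\|_\infty\to0,\qquad \|\nabla V(t)\|_q\to0\quad(2<q<\infty),$$
$$\sup_{y\in\mathbb R^3}\operatorname{Tr}\big|1_{B_1(y)}(\gamma(t)-\gamma_f)1_{B_1(y)}\big|\to0 .$$

**Theorem 1.** For every $0\le\gamma_0\le 1$ with $\mathcal F(\gamma_0)<\infty$ there is a unique solution with $\gamma(0)=\gamma_0$. Its free energy is conserved.

**Theorem 2.**

1. *(All data, weak coupling.)* For every $\mu_0\in\mathbb R$ there is $c_0>0$ such that, if $\mu\le\mu_0T$ and $\omega\le c_0T$, then **every** solution returns to equilibrium.
2. *(Small data, any coupling.)* For all $T,\mu,\kappa$ there is $\delta>0$ such that every solution with $\mathcal F\le\delta$ returns to equilibrium.
3. *(All data, any coupling.)* Plasma oscillations always die out. For every solution and every $s_0>0$,
$$\lim_{t\to\pm\infty}\ \sup_{|s|\le s_0}\|V(t+s)-V(t)\|_\infty=0 .$$

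The hypothesis of part 1 does not involve the initial datum. At fixed $\rho_f$ and $\kappa$ it holds for all large $T$. At fixed $\mu/T$ and $\kappa$ it holds at all high densities.

### Previous results

Lewin and Sabin introduced $\mathcal H$ in [1] in order to study the stability of $\gamma_f$. In [2] they proved global well-posedness and orbital stability for regular short-range interactions $w$, and asked for the weak limit of $\gamma(t)$. Hadama and Hong [3] extended well-posedness to singular short-range interactions.

Return to equilibrium has been proved for *small* perturbations and *bounded* $\hat w$. This began with Lewin and Sabin [4] and was continued by Chen, Hong and Pavlović, Collot and de Suzzoni, Hadama, You, and Smith. Borie, Hadama and Sabin [5] reach the optimal Sobolev and Schatten exponents and survey these works. Nguyen and You [6] include an exchange term.

For the Coulomb interaction, the *linearized* equation was analysed by Nguyen and You [7] and by Bian, Grenier, Lafleche and Nguyen [8]. The nonlinear problem is called a major open problem in [5]. For the classical Vlasov–Poisson system in $\mathbb R^3$, small perturbations of the Poisson equilibrium are treated in [9].

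To my knowledge, Theorem 2 is the first nonlinear damping result for (1). It is also the first return to equilibrium for arbitrarily large data in an interacting Hartree gas at positive density.

We do not prove scattering in norm or a decay rate. No rate depending only on $\mathcal F$ can exist, since time translation preserves $\mathcal F$. For large data outside the regime of part 1, we reduce return to equilibrium to a time-independent problem (Section 6), which we leave open.

### Method

We take limits of space-time translates of a solution. Bounded relative entropy forces the scattering operator of each limit to commute with $\gamma_f$. Inverse scattering then shows that the limiting potential is independent of time. Finally we rule out such static potentials.

The idea that limit trajectories do not radiate comes from work on attractors of dispersive equations, such as that of Komech and of Tao [10]. Section 5 adapts the high-velocity method of Enss and Weder [11]. Turning the long-range Coulomb field into a vector potential goes back to Bohm and Pines. Section 7 uses localized forms of the first and third moment sum rules of the electron gas [12].

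We use the following published results.

* **(A)** [1, Thm 2] $\mathcal H$ is the limit of its finite-rank compressions, decreases under compression, and is weakly lower semicontinuous.
* **(B)** [2, Thms 2 and 9] Let $w$ be a real even Schwartz function with $\hat w\ge0$, and let $\mathcal H(\gamma_0,\gamma_f)<\infty$. The Hartree equation with $V=w*(\rho-\rho_f)$ has a global solution starting from $\gamma_0$. It conserves $T\mathcal H(\gamma,\gamma_f)+\frac12\int V(\rho-\rho_f)$.
* **(C)** [13] For real $V\in L^2(\mathbb R^3)$, the operator $p^2+V$ has no positive eigenvalue.
* **(D)** [14] For orthonormal $\psi_j\in H^1(\mathbb R^3)$, we have $\sum\|\nabla\psi_j\|_2^2\ge c\int(\sum|\psi_j|^2)^{5/3}$.

Rescaling replaces $(T,\mu,\kappa,\omega)$ by $(1,\mu/T,\kappa/\sqrt T,\omega/T)$. **From now on $T=1$.** In Sections 2–6, constants may depend on $\mu$, $\kappa$ and a bound $F$ on the entropy or free energy.

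## 2. What the relative entropy controls

Given $0\le\gamma\le1$ and an orthonormal basis $(e_k)$, put $u_k=\sqrt\gamma\,e_k$ and
$$\rho=\sum_k|u_k|^2,\qquad j=2\operatorname{Im}\sum_k\bar u_k\nabla u_k,\qquad \sigma_{ab}=\operatorname{Re}\sum_k\partial_a\bar u_k\,\partial_bu_k,\qquad\tau=\sum_k|\nabla u_k|^2 .$$
These quantities do not depend on the basis. We write $\rho[A]$ for the density of another operator $A$, and $\sigma_f$ for the constant tensor associated with $\gamma_f$.

Fix a radial $\lambda\in C_c^\infty(B_1)$ with $0\le\lambda\le1$ and $\lambda=1$ near $0$. Put $\Lambda_N=\lambda(p/N)$ and $\Lambda=\Lambda_1$.

**Lemma 3.** If $\mathcal H(\gamma,\gamma_f)\le F$, then
$$\|\sqrt\gamma-\sqrt{\gamma_f}\|_{\rm HS}^2\le F,\qquad \|\gamma-\gamma_f\|_{\rm HS}^2\le4F,\tag{2}$$
$$\sup_y\int_{B_1(y)}(\rho+\tau)\le C,\tag{3}$$
$$\|\Lambda(\rho-\rho_f)\|_2+\|\Lambda(\sigma-\sigma_f)\|_2\le C.\tag{4}$$

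*Proof.* For numbers, $\mathcal H(x,y)\ge\int_y^x\log(s/y)\,ds\ge(\sqrt x-\sqrt y)^2$. If $y\le b<\beta$, this gives
$$(x-\beta)_+\log(\beta/b)\le\mathcal H(x,y),\qquad(\min(x,\beta)-y)^2\le4\beta\,\mathcal H(x,y).$$
By Klein's lemma [1, Lemma 1], the corresponding trace inequalities hold for matrices. They extend to operators by (A) and Fatou's lemma. This proves (2). It also shows that, if $B\le b<\beta$, then $A-B=R+R'$ with $R=(A-\beta)_+$ and
$$\operatorname{Tr}R\le\frac{\mathcal H(A,B)}{\log(\beta/b)},\qquad\|R'\|_{\rm HS}^2\le4\beta\,\mathcal H(A,B).\tag{5}$$

For $n\ge0$ let $J_n=1(n\le|p|<n+1)$ and $P_n=1(n-1\le|p|<n+2)$. Let $h_n$ be the relative entropy of the compressions of $\gamma$ and $\gamma_f$ to $\operatorname{Ran}P_n$. We claim that $\sum h_n\le3F$.

Take finitely many $n$ in one residue class modulo 3, and finite-rank projections $P_n'\le P_n$. Compress both operators by $\sum P_n'$. The compression of $\gamma_f$ is block diagonal. Deleting the off-diagonal blocks of $\gamma$ decreases the trace of any convex function, and leaves the linear term of $\mathcal H$ unchanged. The claim now follows from (A).

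Apply (5) on $\operatorname{Ran}P_n$ with $b=e^{\mu-(n-1)_+^2}$ and $\beta=be^{1+n^2/2}$. We obtain $P_n(\gamma-\gamma_f)P_n=R_n+R_n'$ with $R_n\ge0$ and
$$\sum_n\Big(\langle n\rangle^2\operatorname{Tr}R_n+\langle n\rangle^3\|R_n'\|_{\rm HS}\Big)\le C .$$

Let $a$ be a Schwartz function with $\operatorname{supp}\hat a\subset B_1$. For $|\alpha|,|\alpha'|\le1$, consider the trace-class operator $A_N=\Lambda_Np^\alpha a\,p^{\alpha'}\Lambda_N$. It satisfies
$$A_NJ_n=P_nA_NJ_nP_n,\qquad\|A_NJ_n\|\le C\langle n\rangle^2\|a\|_2,\qquad\|A_NJ_n\|_{\rm HS}\le C\langle n\rangle^3\|a\|_2 .$$
Summing over $n$ gives, uniformly in $N$,
$$|\operatorname{Tr}A_N(\gamma-\gamma_f)|\le C\|a\|_2.\tag{6}$$

Take $\alpha=\alpha'$, and let $a$ range over the translates of a fixed nonnegative function that is at least $1$ on $B_1$. Letting $N\to\infty$ gives (3).

By (3), $(u_k)_k$ and $(\nabla u_k)_k$ belong to $L^2(\langle x\rangle^{-4}dx;\ell^2)$. On this space $\Lambda_N\to1$ strongly. We may therefore pass to the limit in (6) for every $a$, and (4) follows by duality. ∎

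We will also need the regularized Poisson equation
$$(-\Delta+\varepsilon)V=\kappa e^{\varepsilon\Delta}(\rho-\rho_f),\qquad0\le\varepsilon\le1.\tag{7}$$

**Lemma 4.**

(a) If $\mathcal H(\gamma,\gamma_f)\le F$ and $V\in\dot H^1$ solves (7), then $\|V\|_{W^{1,\infty}}\le C(1+\|\nabla V\|_2)$.

(b) If $\gamma_1,\gamma_2$ have relative entropy at most $F$, then
$$\|\rho_1-\rho_2\|_{H^{-1/2}}+\|(1-\Lambda)\Delta^{-1}(\rho_1-\rho_2)\|_\infty+\|\Lambda(j_1-j_2)\|_2\le C\|\sqrt{\gamma_1}-\sqrt{\gamma_2}\|_{\rm HS}.$$

(c) If $0\le\gamma_n\le1$ satisfy (3) uniformly and $\gamma_n\to\gamma$ weakly, then $\chi\gamma_n\chi\to\chi\gamma\chi$ in trace norm for every real $\chi\in C_c^\infty$. In particular, $\rho_n\to\rho$ in $L^1_{\rm loc}$.

*Proof.* Since $|\nabla\sqrt\rho|^2\le\tau$, the Sobolev and Hardy inequalities give
$$\sup_x\int_{B_1(x)}\Big(\rho(y)^3+\frac{\rho(y)}{|x-y|^2}\Big)dy\le C.\tag{8}$$

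(a) Bernstein's inequality controls $\Lambda V$. The kernel of $(1-\Lambda)(p^2+\varepsilon)^{-1}$ is $O(|x|^{-1}\langle x\rangle^{-5})$ and its gradient is $O(|x|^{-2}\langle x\rangle^{-5})$, uniformly in $\varepsilon$. Hence (8) controls $(1-\Lambda)V$.

(b) Put $u_k=\sqrt{\gamma_1}e_k$, $v_k=\sqrt{\gamma_2}e_k$ and $d=(\sum|u_k-v_k|^2)^{1/2}$. Then $\|d\|_2=\|\sqrt{\gamma_1}-\sqrt{\gamma_2}\|_{\rm HS}$ and
$$|\rho_1-\rho_2|\le(\sqrt{\rho_1}+\sqrt{\rho_2})\,d .$$
By (8) and Sobolev's inequality on unit cubes, $\|a\sqrt{\rho_i}\|_2\le C\|a\|_{H^{1/2}}$. This bounds the first term. The second is bounded by Cauchy–Schwarz, (8) and the kernel estimate in (a).

For the third term use
$$\bar u\nabla u-\bar v\nabla v=(\bar u-\bar v)\nabla u-(u-v)\nabla\bar v+\nabla\big(\bar v(u-v)\big).$$
By (3), this writes $j_1-j_2=g_1+\nabla g_2$ with $\sum_Q\|g_i\|_{L^1(Q)}^2\le C\|d\|_2^2$, the sum running over unit cubes. The bound follows because $\Lambda$ has a Schwartz kernel.

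(c) The traces $\operatorname{Tr}(1+p^2+x^2)\chi\gamma_n\chi$ are bounded, and $p^2+x^2$ has compact resolvent. ∎

## 3. Compactness and well-posedness

**Lemma 5.** Let $\gamma_n(t)$ evolve under the propagator $U_n$ of $p^2+V_n(t)$. Suppose that $V_n$ solves (7) with $0\le\varepsilon_n\to0$, and that for all $n$ and $t$
$$\mathcal H(\gamma_n(t),\gamma_f)+\tfrac1{2\kappa}\|\nabla V_n(t)\|_2^2\le F.$$
Then a subsequence converges to a solution $\gamma$ with $\mathcal F(\gamma(t))\le F$. More precisely, $\gamma_n(t)\to\gamma(t)$ weakly and locally in trace norm, $V_n\to V$ locally uniformly in $(t,x)$, and $U_n(t,s)\to U(t,s)$ strongly.

*Proof.* By Lemma 4(a), $V_n(t)$ is bounded in $W^{1,\infty}$. Thus $t\mapsto\langle\phi,\gamma_n(t)\psi\rangle$ is uniformly Lipschitz for $\phi,\psi\in H^2$. Along a subsequence, $\gamma_n(t_n)\to\gamma(t)$ weakly whenever $t_n\to t$.

By Lemma 4(c), the densities converge in $L^1_{\rm loc}$. Hence $V_n(t_n)$ converges, weakly in $\dot H^1$ and locally uniformly, to the unique $\dot H^1$ solution $V(t)$ of the Poisson equation for $\gamma(t)$. So $V$ is continuous and $V_n\to V$ locally uniformly.

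The Dyson series gives $U_n\to U$ strongly, so $\gamma$ evolves under $U$. The free energy bound follows from (A). ∎

For a solution, the functions $u_k(t)=U(t,0)\sqrt{\gamma(0)}e_k=\sqrt{\gamma(t)}U(t,0)e_k$ solve the linear Schrödinger equation. By (3) we may sum their local conservation laws. This gives, in the sense of distributions,
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj=\nabla\Delta\rho-4\operatorname{div}\sigma-2\rho\nabla V.\tag{9}$$

**Proof of Theorem 1.** Apply (B) to the interaction with Fourier multiplier $\kappa e^{-\varepsilon k^2}/(k^2+\varepsilon)$. This multiplier is at most $\kappa/k^2$, so the solutions satisfy the hypothesis of Lemma 5 with $F=\mathcal F(\gamma_0)$. Letting $\varepsilon\to0$ gives a solution with $\mathcal F(\gamma(t))\le\mathcal F(\gamma_0)$.

Now take two solutions with the same datum, on a bounded time interval. Put $\delta V=V_1-V_2$ and
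$$y(t)=\|\sqrt{\gamma_1(t)}-\sqrt{\gamma_2(t)}\|_{\rm HS},\qquad z(t)=\|\delta V(t)\|_\infty+\|\nabla\delta V(t)\|_2 .$$
The operator $\sqrt{\gamma_f}$ is convolution with a Schwartz function, so $\|[\delta V,\sqrt{\gamma_f}]\|_{\rm HS}\le C\|\nabla\delta V\|_2$. By (2), $\|[\delta V,\sqrt{\gamma_2}]\|_{\rm HS}\le Cz$. Duhamel's formula for the square roots then gives $y(t)\le C\int_0^tz$ for $t\ge0$.

By (9), $\partial_t\Delta\Lambda\delta V=\kappa\operatorname{div}\Lambda(j_1-j_2)$. Applying Lemma 4(b) to $(1-\Lambda)\delta V$ and to this equation gives $z(t)\le Cy(t)+C\int_0^ty$. Gronwall's lemma yields $y=0$. Negative times are treated in the same way.

By uniqueness, $\mathcal F(\gamma(t))\le\mathcal F(\gamma(s))$ for all $s$ and $t$. So $\mathcal F$ is conserved. ∎

## 4. Screening and wave operators

The free energy only places $V$ in $L^6$, which allows long-range tails. The next lemma shows that, up to a gauge transformation, the gas screens these tails.

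**Lemma 6.** For every solution, $V=\partial_t\theta+W$ with real $\theta$ and $W$. The Fourier transform of $\theta(t)$ is supported in $B_1$, and
$$\operatorname*{ess\,sup}_t\big(\|\theta\|_{\dot H^1}+\|\partial_t\theta\|_{\dot H^1}+\|W\|_2\big)\le C .$$
If $V$ is independent of time, then $\theta=0$.

*Proof.* The Poisson equation gives
$$(\rho-\rho_f)\nabla V=-\kappa^{-1}\operatorname{div}\big(\nabla V\otimes\nabla V-\tfrac12|\nabla V|^2I\big).$$
Eliminating $j$ from (9), we obtain $-\Delta(\partial_t^2+\omega^2)V=\kappa\,\partial_a\partial_b\Sigma_{ab}$, where
$$\Sigma=4(\sigma-\sigma_f)-\Delta(\rho-\rho_f)I-\kappa^{-1}\big(2\nabla V\otimes\nabla V-|\nabla V|^2I\big).$$
By (4), and because $\Lambda$ maps $L^1$ to $L^2$, the tensor $\Lambda\Sigma$ is bounded in $L^2$. There are no nonzero harmonic functions in $L^6$, so
$$(\partial_t^2+\omega^2)\Lambda V=G:=-\kappa\,\Delta^{-1}\partial_a\partial_b\Lambda\Sigma_{ab},\qquad\|G(t)\|_{H^1}\le C .$$
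Thus $\Lambda V$ and $\partial_t^2\Lambda V$ are bounded in $\dot H^1$. By interpolation in time, so is $\partial_t\Lambda V$. Take $\theta=-\omega^{-2}\partial_t\Lambda V$ and $W=(1-\Lambda)V+\omega^{-2}G$. ∎

For a Schwartz function $\phi$, write $\phi(t)=e^{-itp^2}\phi$. Let $\zeta(t)$ be smooth and real, and put $\Theta=\zeta\theta$. Direct differentiation gives
$$\frac d{dt}\Big(U(0,t)e^{-i\Theta}\phi(t)\Big)=iU(0,t)e^{-i\Theta}Z(t)\phi(t),\tag{10}$$
where $Z$ is the symmetric operator
$$Z=\underbrace{(1-\zeta)V-\zeta'\theta}_{Z_0}+\zeta\underbrace{\big(W-2\nabla\theta\cdot p+i\Delta\theta+\zeta|\nabla\theta|^2\big)}_{Z_1}.$$
For $0\le\zeta\le1$, the coefficients of $Z_1$ are bounded in $L^2$ by Lemma 6 and Bernstein's inequality.

**Lemma 7.** The strong limits $\Omega_\pm=\lim_{t\to\pm\infty}U(0,t)e^{-itp^2}$ exist. For Schwartz $\phi$ and $\pm t\ge1$,
$$\|\Omega_\pm\phi-U(0,t)\phi(t)\|_2\le C_\phi|t|^{-1/2},\tag{11}$$
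uniformly over solutions with $\mathcal F\le F$.

*Proof.* Take $\zeta=1$. The free dispersive estimate gives $\|Z\phi(t)\|_2\le C_\phi|t|^{-3/2}$, so (10) is integrable. Moreover,
$$\|(e^{-i\theta}-1)\phi(t)\|_2\le\|\theta\|_6\|\phi(t)\|_3\le C_\phi|t|^{-1/2}.\qquad∎$$

The *scattering operator* of the solution is $S=\Omega_+^*\Omega_-$. We do not need it to be unitary. The time translate $\gamma(\cdot+s)$ has wave operators and scattering operator
$$U(s,0)\Omega_\pm e^{isp^2},\qquad e^{-isp^2}Se^{isp^2}.\tag{12}$$

## 5. The scattering operator determines the potential

**Proposition 8.** Two solutions with the same scattering operator have the same potential at time $0$.

*Proof.* Fix a Schwartz function $g\ge0$ whose transform $\hat g(k)=\int g(v)e^{-ik\cdot v}dv$ is radial, nonnegative, compactly supported and not zero. Let $\mathbb E_R$ denote integration against $R^{-3}g(v/R)\,dv$.

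Let $\hat\phi,\hat\psi\in C_c^\infty$ have disjoint supports, and put $\phi_v=e^{iv\cdot x}\phi$ and $\psi_v=e^{iv\cdot x}\psi$. We will prove
$$\lim_{R\to\infty}R\,\mathbb E_R\langle\phi_v,S\psi_v\rangle=-ic_g\int V(0,x)\,\big(|p|^{-1}(\bar\phi\psi)\big)(x)\,dx,\tag{13}$$
where $c_g>0$ is defined by $\int_{\mathbb R}\hat g(2sk)\,ds=c_g/|k|$.

This implies the proposition. We may translate $\phi$ and $\psi$ together, and we may arrange that the transform of $\bar\phi\psi$ is nonzero at any given $k\ne0$. So the difference of the two potentials has Fourier support in $\{0\}$. Since it lies in $L^6$, it vanishes.

Fix $L\ge1$. Choose $0\le\zeta\le1$ with $\zeta=0$ for $|t|\le L$ and $\zeta=1$ for $|t|\ge2L$. Put $\Phi(t)=U(0,t)e^{-i\Theta}\phi_v(t)$, and define $\Psi$ in the same way from $\psi_v$. Since $\langle\Phi(-\infty),\Psi(-\infty)\rangle=\langle\phi,\psi\rangle=0$,
$$\langle\phi_v,S\psi_v\rangle=\int\langle\Phi'(t),\Psi(-\infty)\rangle\,dt .$$
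Replace $\Psi(-\infty)$ by $\Psi(t)$, at a cost of at most $\int\|\Phi'\|_2\int\|\Psi'\|_2$. By (10) and Cauchy–Schwarz in $v$,
$$\Big|\mathbb E_R\langle\phi_v,S\psi_v\rangle+i\int\mathbb E_R\langle\phi_v(t),Z\psi_v(t)\rangle\,dt\Big|\le N_R(\phi)N_R(\psi),\tag{14}$$
where $N_R(\phi)=\int\big(\mathbb E_R\|Z\phi_v(t)\|_2^2\big)^{1/2}dt$.

*The error.* Recall that $\phi_v(t,x)=e^{iv\cdot x-itv^2}\phi(t,x-2tv)$. For $2\le q\le\infty$,
$$\Big(\mathbb E_R\,\langle v/R\rangle^2\|a\,b(\cdot-2tv)\|_2^2\Big)^{1/2}\le C|Rt|^{-3/q}\|a\|_q\|b\|_2.\tag{15}$$
Indeed, the weighted average of $|b(x-2tv)|^2$ has $L^1$ norm at most $C\|b\|_2^2$ and $L^\infty$ norm at most $C|Rt|^{-3}\|b\|_2^2$.

Apply (15) with $q=2$ to $\zeta Z_1$. The derivative in $Z_1$ costs a factor $R$, so the contribution to $N_R$ is at most
$$C\int_{|t|\ge L}R\,|Rt|^{-3/2}dt\le C(RL)^{-1/2},$$
with $C$ independent of $L$.

The function $Z_0(t)$ is bounded in $L^6$ and vanishes for $|t|\ge2L$. By (15) with $q=6$,
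$$R^{1/2}\big(\mathbb E_R\|Z_0\phi_v(t)\|_2^2\big)^{1/2}\le C|t|^{-1/2}\|Z_0(t)\|_6 .$$
For fixed $t\ne0$, the left side tends to $0$ as $R\to\infty$. To see this, approximate $Z_0(t)$ in $L^6$ by $L^2$ functions and use $q=2$. By dominated convergence, $Z_0$ contributes $o(R^{-1/2})$ to $N_R$. Hence
$$\limsup_{R\to\infty}R\,N_R(\phi)N_R(\psi)\le C/L.\tag{16}$$

*The main term.* We have $\mathbb E_R\,b(\cdot-2tv)=\hat g(2Rtp)b$. With an extra factor $v$, the multiplier is a multiple of $(\nabla\hat g)(2Rtp)$. The functions $b$ occurring in (14) are $\overline{\phi(t)}\psi(t)$ and $\overline{\phi(t)}\,p\psi(t)$. Their Fourier supports lie in a fixed compact set that excludes $0$.

The integrand in (14) therefore vanishes unless $|t|\le C/R$. For large $R$ we have $Z=V$ in this range. With $t=s/R$, the integral multiplied by $R$ equals
$$\int_{|s|\le C}\int V(s/R,x)\,\Big[\hat g(2sp)\big(\overline{\phi(s/R)}\,\psi(s/R)\big)\Big](x)\,dx\,ds .$$
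Since $V$ is bounded and continuous, this tends to $c_g\int V(0)\,|p|^{-1}(\bar\phi\psi)$. Letting $L\to\infty$ in (16) proves (13). ∎

## 6. Limit solutions have static potentials

Let $\gamma$ be a solution, let $|t_n|\to\infty$, and let $x_n\in\mathbb R^3$ be arbitrary. The translates
$$\gamma_n(t)=e^{ix_n\cdot p}\gamma(t+t_n)e^{-ix_n\cdot p}$$
are solutions with the same free energy and with potentials $V(t+t_n,x+x_n)$. By Lemma 5, a subsequence converges to a solution $\gamma_\infty$. We call it a *limit solution*.

**Proposition 9.** The potential $V_\infty$ of a limit solution is independent of time. If $V_\infty=0$, then $\gamma_\infty=\gamma_f$.

*Proof.* Consider
$$K_\pm=\gamma(0)\Omega_\pm-\Omega_\pm\gamma_f=\operatorname*{s-lim}_{t\to\pm\infty}U(0,t)\big(\gamma(t)-\gamma_f\big)e^{-itp^2}.$$
By (2), $K_\pm$ is Hilbert–Schmidt, hence compact. By (12), the corresponding operator for $\gamma_n$ is
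$$K^n_\pm=e^{ix_n\cdot p}\,U(t_n,0)\,K_\pm\,e^{it_np^2}e^{-ix_n\cdot p}.$$
The dispersive estimate shows that $e^{it_np^2}e^{-ix_n\cdot p}\to0$ weakly. So $K_\pm^n\to0$ strongly.

By (11) and Lemma 5, the wave operators of $\gamma_n$ converge strongly to those of $\gamma_\infty$. Therefore
$$\gamma_\infty(0)\,\Omega^\infty_\pm=\Omega^\infty_\pm\,\gamma_f\tag{17}$$
for both signs. It follows that
$$S_\infty\gamma_f=(\Omega_+^\infty)^*\gamma_\infty(0)\Omega_-^\infty=\gamma_fS_\infty .$$
Since $f$ is injective, $S_\infty$ commutes with $e^{isp^2}$. By (12), all time translates of $\gamma_\infty$ have the same scattering operator. Proposition 8 gives $V_\infty(s)=V_\infty(0)$.

If $V_\infty=0$, then $\Omega_\pm^\infty=1$, and (17) gives $\gamma_\infty=\gamma_f$. ∎

For real $V\in H^1\cap W^{1,\infty}$, put $H=p^2+V$ and $P=1(H\le0)$. Since $V$ tends to $0$ at infinity, $\operatorname{Ran}P$ is spanned by eigenfunctions. Call $V$ a *static potential* if
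$$-\Delta V=\kappa(\rho-\rho_f),\qquad\rho=\rho[f(H)(1-P)]+\sum_jn_j|\psi_j|^2,\qquad0\le n_j\le1,\tag{18}$$
for some orthonormal basis $(\psi_j)$ of $\operatorname{Ran}P$ with $H\psi_j=E_j\psi_j$.

For $h=f$ or $h(E)=e^{-E}$, we will use the formula
$$h(H)-h(p^2)=\frac1{2\pi i}\int_\Gamma h(z)(z-p^2)^{-1}V(z-H)^{-1}dz,\tag{19}$$
where $\Gamma$ bounds the half-strip $\operatorname{Re}z>-\|V\|_\infty-1$, $|\operatorname{Im}z|<1$. On $\Gamma$ we have $\|a(z-H)^{-1}\|_{\rm HS}\le C_V\langle z\rangle\|a\|_2$, and likewise for $p^2$. Thus the operator (19) is Hilbert–Schmidt and, by duality, its density lies in $L^2$.

**Lemma 10.** If the potential of a solution is independent of time, then it is a static potential.

*Proof.* Lemmas 4 and 6 give $V\in H^1\cap W^{1,\infty}$. By (2) and (19), $\gamma(0)-f(H)$ is Hilbert–Schmidt. Apply the mean ergodic theorem to conjugation by $e^{-itH}$ on the Hilbert–Schmidt class. It gives
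$$\frac1s\int_0^s\gamma(t)\,dt\longrightarrow\bar\gamma=f(H)+K,$$
where $K$ is self-adjoint, compact and commutes with $e^{itH}$.

The eigenspaces of $K$ for nonzero eigenvalues are finite dimensional, so they are spanned by eigenfunctions of $H$. By (C), $K=PKP$. Diagonalizing $K$ and $H$ together on $\operatorname{Ran}P$ shows that $\rho[\bar\gamma]$ has the form (18).

The time averages all have the same density $\rho_f-\kappa^{-1}\Delta V$, and they satisfy (3) uniformly. By Lemma 4(c), $\bar\gamma$ has this density too. ∎

## 7. Nonexistence of static potentials

In this section $\mu\le\mu_0$, and the constants $c,C$ depend **only on $\mu_0$**. For $E\ge-1$, both $f(E)$ and $-f'(E)$ lie between $c\rho_fe^{-E}$ and $C\rho_fe^{-E}$.

Let $V$ be a static potential, let $V_-=\max(-V,0)$, and let $M=\|V_-\|_\infty$ be its depth. Write $\rho_P$ and $\tau_P$ for the density and kinetic density of $P$.

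The Feynman–Kac formula gives $\rho[e^{-sH}]\le e^{sM}(4\pi s)^{-3/2}$. Hence $\rho$ and $\rho_P$ are bounded, and $V\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Since $P\le e^{-sH}$, optimizing in $s$ gives
$$\rho_P\le CM^{3/2}.\tag{20}$$

### Shallow wells

**Lemma 11.** There is $m=m(\mu_0)\in(0,1)$ such that $M\le m\min(1,\omega^{-4})$ implies $V=0$.

*Proof.* Assume $M\le1$. Since $E_j\le0$,
$$\|\nabla\psi_j\|_2^2\le-\langle\psi_j,V\psi_j\rangle\le\langle\psi_j,V_-\psi_j\rangle .$$
Apply (D) and Hölder's inequality to finite subfamilies. This gives $\rho_P\in L^{5/3}$ and $\int V_-\rho_P\le C\int V_-^{5/2}$. In particular $\rho-\rho_f\in L^2$.

For $h=f$ or $h(E)=e^{-E}$, put
$$I_h=-\int V\big(\rho[h(H)]-\rho[h(p^2)]\big),$$
and write $I_{\exp}$ in the second case. Multiply (18) by $V$ and use $n_j\ge0$:
$$\kappa^{-1}\|\nabla V\|_2^2+I_f=\sum_j\big(n_j-f(E_j)\big)\langle\psi_j,V\psi_j\rangle\le f(-1)\int V_-\rho_P\le C\rho_fM^{1/2}\|V_-\|_2^2.\tag{21}$$

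Let $H_s=p^2+sV$. Differentiating the contour integral for $h(H_s)$ in $s$ gives
$$I_h=-\int_0^1ds\iint\frac{h(E)-h(E')}{E-E'}\,d\nu_s(E,E').$$
Here $\nu_s(A\times B)=\|1_A(H_s)V1_B(H_s)\|_{\rm HS}^2$ defines a positive measure on $[-1,\infty)^2$. The bound $-f'(E)\ge c\rho_fe^{-E}$ therefore implies $I_f\ge c\rho_fI_{\exp}$.

Let $b_s$ be the Brownian bridge from $0$ to $0$ associated with $e^{\Delta}$, and put $Y=\int_0^1V(x+b_s)\,ds$. The measure on loops $x+b$ is invariant under rotation of the time parameter. So the Feynman–Kac formula gives
$$(4\pi)^{3/2}I_{\exp}=\int\mathbb E\big[V(x)(1-e^{-Y})\big]dx=\int\mathbb E\big[Y(1-e^{-Y})\big]dx\ge\int\mathbb E\,Y_-^2\,dx .$$
Also $\int\mathbb E|Y-V(x)|^2dx\le C\|\nabla V\|_2^2$. Hence $\|V_-\|_2^2\le C(I_{\exp}+\|\nabla V\|_2^2)$.

Dividing (21) by $\rho_f$, we obtain
$$2\omega^{-2}\|\nabla V\|_2^2+cI_{\exp}\le CM^{1/2}\big(I_{\exp}+\|\nabla V\|_2^2\big).$$
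For small $m$ this forces $V=0$. ∎

### Deep wells

If $M>0$, translate so that $V(0)=-M$, and put $u=V+M$. Then $u\ge0$, $u(0)=0$ and $\Delta u\le\omega^2/2$. With $G_r=(4\pi)^{-1}(|x|^{-1}-r^{-1})_+$, Green's formula reads
$$0\le\frac1{4\pi r^2}\int_{\partial B_r}u=\kappa\int G_r\,(\rho_f-\rho).\tag{22}$$
We have $\int G_r=r^2/6$, and $G_{2r}\ge(8\pi r)^{-1}$ on $B_r$. It follows that, for all $r>0$,
$$\int_{B_r}\rho\le C\rho_fr^3,\qquad\int_{B_r}u\le C\omega^2r^5,\qquad\int_{B_r}|\nabla u|\le C\omega^2r^4.\tag{23}$$
The last bound follows from the first two and the interior estimate $\int_{B_r}|\nabla u|\le C\int_{B_{2r}}(r|\Delta u|+r^{-1}|u|)$.

The next lemma shows that a deep well would attract more particles of positive energy than (23) allows.

**Lemma 12.** There are $\omega_1>0$ and $M_1<\infty$, depending only on $\mu_0$, such that $\omega\le\omega_1$ implies $M\le M_1$.

*Proof.* Assume $M\ge1$ and put $\ell=L\sqrt M$, with $L\ge1$ to be chosen. Fix a nonzero real $a_0\in C_c^\infty(B_1)$ and let $a(x)=a_0(x/\ell)$.

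Since $V\in W^{1,\infty}$, we have $\psi_j\in H^3$. For real $\chi\in C_c^\infty$,
$$\langle\chi\psi_j,(H-E_j)\chi\psi_j\rangle=\int|\nabla\chi|^2|\psi_j|^2.\tag{24}$$
Together with (20), this gives $\int_{B_\ell}\tau_P\le CM^{5/2}\ell^3$.

For a smooth real vector field $X$ supported in $B_\ell$, let $D_X=X\cdot\nabla+\frac12\operatorname{div}X$. For $B=a$ or $B=D_X$, define
$$\mathcal E(B)=\sum_j\langle B\psi_j,(H-E_j)B\psi_j\rangle .$$
The components $PB\psi_j$ contribute $\sum_{i,j}(E_i-E_j)|\langle\psi_i,B\psi_j\rangle|^2$. This sum converges absolutely, and it vanishes by antisymmetry. We may therefore replace $B\psi_j$ by $(1-P)B\psi_j$ in $\mathcal E(B)$. In particular, $\mathcal E(B)\ge0$.

On $\operatorname{Ran}(1-P)$ we have $H-E_j\le1(0<H\le1)+(H-E_j)^3$. Also $(H-E_j)a\psi_j=-2D_{\nabla a}\psi_j$. By (18) and (23),
$$\mathcal E(a)\le\int a^2\rho[1(0<H\le1)]+4\mathcal E(D_{\nabla a})\le C\ell^3+4\mathcal E(D_{\nabla a}).\tag{25}$$

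*Upper bound on $\mathcal E(D_{\nabla a})$.* Since $D_X$ is skew-symmetric,
$$2\mathcal E(D_X)=\sum_j\big\langle\psi_j,[[p^2,D_X],D_X]\psi_j\big\rangle+\int\rho_P\,(X\cdot\nabla)^2V .$$
Use the four fields $X_0=\nabla a$ and $X_k=\mathbf e_k\times\nabla a$, where $\mathbf e_1,\mathbf e_2,\mathbf e_3$ is the standard basis of $\mathbb R^3$. The double commutator is a differential operator of order two. By scaling, its contribution is at most $C\int_{B_\ell}(\ell^{-4}\tau_P+\ell^{-6}\rho_P)$.

The four fields satisfy $\sum_{k=0}^3X_k\otimes X_k=|\nabla a|^2I$. So the Hessian of $V$ enters their sum only through $\Delta V\le\omega^2/2$:
$$\sum_{k=0}^3(X_k\cdot\nabla)^2V\le C\big(\omega^2\ell^{-2}+\ell^{-3}|\nabla u|\big)1_{B_\ell}.$$
Each $\mathcal E(D_{X_k})$ is nonnegative. Using (20) and (23), we get
$$\mathcal E(D_{\nabla a})\le\sum_{k=0}^3\mathcal E(D_{X_k})\le CM^{3/2}\ell\,(L^{-2}+\omega^2).\tag{26}$$

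*Lower bound on $\mathcal E(a)$.* Let $\chi=\ell\,\partial_1a$ and $\Pi=1(p^2\le M/4)$. By (24), $\mathcal E(a)\ge\ell^{-2}\operatorname{Tr}\chi P\chi$. Since $MP\ge-H$,
$$M\operatorname{Tr}\chi P\chi\ge-\operatorname{Tr}\Pi\chi H\chi\Pi\ge\rho[\Pi]\int\Big(\tfrac34M\chi^2-|\nabla\chi|^2-u\chi^2\Big).$$
Here $\rho[\Pi]=cM^{3/2}$. By (23),
$$\mathcal E(a)\ge M^{3/2}\ell\,\big(c-CL^{-2}-C\omega^2L^2\big).\tag{27}$$

Choose $L$ large and then $\omega_1$ small. Then (25)–(27) give $M^{3/2}\ell\le C\ell^3=CL^2M\ell$. Hence $M\le C^2L^4$. ∎

### Intermediate wells

**Proposition 13.** There is $c_0=c_0(\mu_0)>0$ such that, if $\mu\le\mu_0$ and $\omega\le c_0$, the only static potential is $0$.

*Proof.* Otherwise there are nonzero static potentials $V_n$, with parameters $\mu_n\le\mu_0$ and $\omega_n\to0$. By Lemmas 11 and 12, we may assume that $M_n\to M\in(0,\infty)$.

We may also assume that $\mu_n$ converges in $[-\infty,\mu_0]$. Then $f_n/\rho_{f_n}$ converges locally uniformly to a positive continuous function $\tilde f$ with
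$$\frac1{4\pi^2}\int_0^\infty\tilde f(E)\sqrt E\,dE=1 .$$
Since $M>0$, we can choose $\eta\in C_c((0,\infty))$ with $0\le\eta<\tilde f$ and
$$\rho[\eta(p^2-M)]=\frac1{4\pi^2}\int_0^\infty\eta(E)\sqrt{E+M}\,dE>1.\tag{28}$$

Centre each $V_n$ at a minimum. By (23), $0\le u_n\to0$ in $L^1_{\rm loc}$. For $\phi\in C_c^\infty$,
$$\|(p^2+u_n+1)^{-1}(p^2+1)\phi-\phi\|_2=\|(p^2+u_n+1)^{-1}u_n\phi\|_2\le\|\sqrt{u_n}\,\phi\|_2\to0 .$$
Thus $H_n\to p^2-M$ in the strong resolvent sense.

For large $n$, (18) gives $\rho_n\ge\rho_{f_n}\,\rho[\eta(H_n)]$. By (22) and Fatou's lemma,
$$\int G_1\ \ge\ \liminf_n\int G_1\,\rho[\eta(H_n)]\ \ge\ \rho[\eta(p^2-M)]\int G_1 .$$
This contradicts (28). ∎

## 8. Proof of Theorem 2

Suppose that part 3 fails. Then there are $|t_n|\to\infty$, $x_n\in\mathbb R^3$ and $s_n\to s$ such that $|V(t_n+s_n,x_n)-V(t_n,x_n)|$ stays bounded away from $0$. A corresponding limit solution has $V_\infty(s,0)\ne V_\infty(0,0)$. This contradicts Proposition 9.

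By Proposition 9 and Lemma 10, every limit solution has a static potential $V_\infty$. Under the hypothesis of part 1, $V_\infty=0$ by Proposition 13.

In part 2, take $\delta\le1$ and $\mu_0=\mu$. Then $\|V_\infty\|_6\le C\sqrt\delta$, and $\|\nabla V_\infty\|_\infty\le C$ by Lemma 4(a), with $C=C(\mu,\kappa)$. So $\|V_\infty\|_\infty$ is small when $\delta$ is small, and $V_\infty=0$ by Lemma 11.

In both cases, Proposition 9 shows that every limit solution equals $\gamma_f$. The sequences $|t_n|\to\infty$ and $x_n$ were arbitrary. Lemma 5 therefore gives $\|V(t)\|_\infty\to0$, together with local trace-norm convergence uniformly in the centre of the ball.

It remains to treat the field. By (2) and Lemma 4(a), (b) with $\gamma_2=\gamma_f$, the field $\nabla V(t)$ is bounded in $H^{1/2}\cap L^\infty$. Thus $(1-\Lambda_N)\nabla V(t)$ is $O(N^{-1/2})$ in $L^2$ and bounded in $L^\infty$, uniformly in $t$.

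For fixed $N$, the remaining part $\Lambda_N\nabla V(t)$ is bounded in $L^2$, and its $L^\infty$ norm is at most $CN\|V(t)\|_\infty\to0$. Interpolating, and letting first $|t|\to\infty$ and then $N\to\infty$, gives $\|\nabla V(t)\|_q\to0$ for $2<q<\infty$. ∎
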